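\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{corE}{Corollary E}
\newtheorem*{corF}{Corollary F}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{question*}{Question}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\IC}{\mathrm{IC}}
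\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\pfd}{\mathrm{perfd}}
\newcommand{\Ainf}{A_{\inf}}
\newcommand{\bA}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\m}{\mathfrak m}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Hodge filtrations in mixed characteristic]{Hodge filtrations in mixed characteristic:\\ test modules of every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a reduced equidimensional ring, flat and of finite type over the Witt vectors of a perfect field. We show that the divided power thickenings of the absolute integral closure $R^+$ compute the whole of Saito's Hodge filtration on the intersection cohomology $\cD$-module of $R[1/p]$, and give it a canonical coherent integral model. The lowest step is the test module of Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek. We deduce that the higher multiplier ideals of a function $f$ are traces of powers of one ideal, generated by $f$, its partial derivatives, and a derivative with respect to $p$. The prime $p$ is fixed and arbitrary. Applications include a formula for the minimal exponent, a Fedder-type lower bound for it, and subadditivity in the Hodge level.
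\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The multiplier module of a complex variety is the first step of an infinite filtration, Saito's Hodge filtration on the intersection cohomology $\cD$-module \cite{Sai88}. In the same way, the multiplier ideals of a hypersurface are the first of its Hodge ideals \cite{MP19} and of its higher multiplier ideals \cite{Sai16,SY}. The later steps detect the minimal exponent and higher rational singularities, about which multiplier ideals say nothing once the singularities are rational.

In mixed characteristic the first step is now well understood. Building on the Cohen--Macaulayness of $R^+$ \cite{Bha}, the authors of \cite{BMP24} constructed a coherent test module from traces of finite covers and alterations. They proved that it becomes the multiplier module after inverting $p$. Their proof, through the $p$-adic Riemann--Hilbert functor of Bhatt and Lurie, is modeled on Saito's theory, but its conclusion concerns only the lowest Hodge level.

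\subsection{The motivating question}

\begin{question*}
Does $R^+$ determine the entire Hodge filtration? If so, is there a coherent theory of test modules and test ideals at every level, whose generic fiber is the Hodge-theoretic one?
\end{question*}

Traces from finite covers take values in $\omega_R$, whereas the $k$-th Hodge piece lives on the $k$-th infinitesimal neighborhood of $\Spec R$ in a smooth ambient space. So one needs to thicken $R^+$. We show that Fontaine's universal thickening answers both parts of the question.

In characteristic $p$, Kawakami and Witaszek \cite{KW24,KW26} have used the Cartier operator to define analogs of higher Du Bois and higher rational singularities, and have compared them with characteristic zero by reduction modulo $p$. Our comparison is an equality of modules at each fixed prime, with no assumption on the reduction.

\subsection{The main results}

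\begin{setting}\label{set}
Let $W$ be the Witt ring of a perfect field of characteristic $p$, and let $K=W[1/p]$. Let $A$ be a domain which is \'etale over $W[x_1,\dots,x_n]$; we use these coordinates to identify $\omega_A$ with $A$. Let $R=A/I$ be reduced and $p$-torsion free, with all components of codimension $c$. Put
\[ d=n+1-c,\qquad Z=\Spec R[1/p],\qquad \cH=H^c_I(A).\]
Let $\IC_Z\subseteq\cH[1/p]$ be the intersection cohomology $\cD$-module. We index its Hodge filtration so that the first nonzero step is $F_0$. Let $R^+$ be the product of the absolute integral closures of the components of $R$. The letter $x$ denotes a closed point of $\Spec R/p$, and $\wh A$ denotes the completion of $A$ at $x$. We write $\wh M=M\otimes_A\wh A$, and $(-)^\wedge$ for derived $p$-completion.
\end{setting}

This covers every integral affine scheme which is flat and of finite type over a complete mixed characteristic DVR with perfect residue field.

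Let $J$ be the kernel of $A\otimes_W\Ainf(R^{+\wedge})\to R^{+\wedge}$. Let $\bA_k(R^+)$ be the divided power envelope of $J$ modulo $J^{[k+1]}$, so that $\bA_0(R^+)=R^{+\wedge}$. Put $\varpi=[p^\flat]$. For $\epsilon\in\mathbf Z[1/p]_{\ge0}$, define
\[
\tau_k^+(R,\varpi^\epsilon)_x=\big\{\phi(\varpi^\epsilon)\;\big|\;\phi\in\Hom_A(\bA_k(R^+),\wh\cH)\big\}\subseteq\wh\cH .
\]
When $\epsilon=0$ we write $\tau_k^+(R)_x$.

\begin{thmA}[Theorems \ref{thm:generic} and \ref{thm:coherent}]
In Setting \ref{set}, the following hold for every $k\ge0$.
\begin{enumerate}
\item For every $x$, we have $\tau_k^+(R)_x[1/p]=F_k\IC_Z\otimes_A\wh A$.
\item There is a unique finitely generated submodule $\tau_k(R)\subseteq\cH$ such that
\[\tau_k(R)[1/p]=F_k\IC_Z\quad\text{and}\quad \tau_k(R)\otimes_A\wh A=\tau_k^+(R,\varpi^\epsilon)_x\]
for every $x$ and $0<\epsilon\ll1$.
\item The modules $\tau_k(R)$ increase with $k$, commute with localization, and satisfy $\partial_i\tau_k(R)\subseteq\tau_{k+1}(R)$. If $R$ is a domain, then $\tau_0(R)$ is the test module $\tau^a_{\rm alt}(\omega_R)$ of \cite{BMP24}.
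\end{enumerate}
\end{thmA}

For pairs, the thickening can be removed from the statement. Let $0\ne f\in A$, let $B=A^{+\wedge}$, and let $\xi$ generate the kernel of $\Ainf(B)\to B$. Choose a $W$-algebra lift $\iota:A\to\Ainf(B)/\xi^2$ of $A\to B$ and a system $f^\flat$ of $p$-power roots of $f$. Define $\partial_pf\in B$ and the \emph{absolute Jacobian ideal} by
\[
\iota(f)-[f^\flat]=\xi\cdot\partial_pf,\qquad
\Jac^+(f)=(f,\partial_1f,\dots,\partial_nf,\partial_pf)\subseteq B .
\]
This ideal does not depend on the choices. It is a perfectoid counterpart of the Jacobian ideals formed with $p$-derivations in \cite{HJ}. For an ideal $\mathfrak b\subseteq B$, let $\tr_x(\mathfrak b)\subseteq\wh A$ be the sum of its images under all $A$-linear maps $B\to\wh A$.

For rational $0\le\lambda<1$, let $\cJ_k(f^\lambda)\subseteq A[1/p]$ be the higher multiplier ideal of \cite{SY}. It is the step $\widetilde V^{>k+\lambda}$ of Saito's microlocal $V$-filtration, and $\cJ_0(f^\lambda)$ is the usual multiplier ideal.

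\begin{thmB}[Section \ref{ss:B}]
There is a unique ideal $\tau_k(f^\lambda)\subseteq A$ such that
\[
\tau_k(f^\lambda)[1/p]=\cJ_k(f^\lambda)\quad\text{and}\quad
\tau_k(f^\lambda)\wh A=\tr_x\big((pf)^\epsilon f^\lambda\,\Jac^+(f)^k\big)
\]
for every closed point $x$ of $\Spec A/p$ and $0<\epsilon\ll1$.
\end{thmB}

\begin{thmC}[Properties of higher test ideals, Section \ref{ss:C}]
Let $f,g\in A$ be nonzero.
\begin{enumerate}
\item \textnormal{(Test ideals):} $\tau_0(f^\lambda)$ is the test ideal $\tau(A,f^\lambda)$ of \cite{BMP24}.
\item \textnormal{(Subadditivity):} If $\lambda+\mu<1$, then $\tau_{k+l}(f^{\lambda+\mu})\subseteq\tau_k(f^\lambda)\cdot\tau_l(f^\mu)$.
\item \textnormal{(Products):} $\tau_k((fg)^\lambda)\subseteq\sum_{i+j=k}g^if^j\,\tau_i(f^\lambda)\,\tau_j(g^\lambda)$.
\item \textnormal{(Restriction):} If $u:A\to A_1$ is any map of $W$-algebras as in Setting \ref{set} and $u(f)\neq0$, then $\tau_k(u(f)^\lambda)\subseteq\tau_k(f^\lambda)A_1$.
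\end{enumerate}
Statements \textnormal{(2)--(4)} also hold for the ideals $\cJ_k$ on smooth complex varieties.
\end{thmC}

We have not found (2) in the literature even over $\mathbf C$. The subadditivity theorem of \cite{MP18} is in the divisor, like (3). By \cite[Theorem 1]{Sai16}, statement (2) implies that the Hodge ideals of a reduced divisor $D$ satisfy $I_{k+l+1}(D)\subseteq I_k(D)I_l(D)+\cO(-D)$.

\subsection{Other applications}

\subsubsection*{Higher rational singularities as a splitting condition}
\begin{corD}
Let $R=A/f$ be as in Setting \ref{set}. Then $Z$ has $k$-rational singularities at all points specializing to $x$ if and only if some $A$-linear map $\bA_k(R^+)\to\wh A/f^{k+1}$ sends $1$ to a power of $p$.
\end{corD}

\subsubsection*{The minimal exponent}
The minimal exponent $\widetilde\alpha(f)$ is the negative of the largest root of the reduced Bernstein--Sato polynomial. It can be read off from ideal membership in $B$.

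\begin{corE}
Let $\mathfrak p\subseteq A$ be the ideal of a $W$-point at which $f$ and all the $\partial_if$ vanish. Then $\widetilde\alpha_{\mathfrak p}(f)>k+\lambda$ if and only if $f^{\lambda+\epsilon}(\partial_pf)^k\notin\mathfrak pB$ for some $\epsilon>0$.
\end{corE}

\subsubsection*{A Fedder-type criterion}
Let $\varphi$ be the Frobenius lift on $W[x_1,\dots,x_n]$ with $\varphi(x_i)=x_i^p$, and put $\Delta(f)=(\varphi(f)-f^p)/p$. Essentially the same polynomial appears in the criterion for quasi-$F$-splitting in \cite{KTY}.

\begin{corF}
Let $f\in W[x_1,\dots,x_n]$ be nonzero modulo $p$. Let $q=p^e$ with $e\geq1$, and let $0\le a<q$. If
\[f^a\,\Delta(f)^{kq/p}\notin(p,x_1^q,\dots,x_n^q),\]
then $\widetilde\alpha(f)>k+a/q$ at every point of $\{f=0\}$ of characteristic zero specializing to the origin.
\end{corF}

For $k=0$ this is the usual bound of the log canonical threshold by the $F$-pure threshold. For $f=x_1x_2-x_3x_4$ and $p$ odd, the coefficient of $(x_1x_2x_3x_4)^{p-1}$ in $f^{p-2}\Delta(f)$ is $1$ modulo $p$. This gives $\widetilde\alpha(f)>2-2/p$, and the true value is $2$.

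\subsection{Idea of the proof}
The ring $\bA_k(R^+)$ is the value on $R^+$ of a functor defined on all $A$-schemes, the truncated derived de Rham complex. We take this point of view from Beilinson \cite{Bei}. On a resolution $Y$ of $Z$, the same functor is dual to the $k$-th Hodge piece of the direct image of $\omega_Y$. Theorem A(1) therefore says that, up to a power of $p$, a local cohomology class dies on $R^+$ exactly when it dies on an integral model of $Y$.

One implication follows from Bhatt's theorem on killing coherent cohomology. The other has three steps. First, by Hodge--Tate theory, it suffices to kill the class on the pro-\'etale site of $Y$. Second, perfectoid descent along a Noether normalization does this after multiplying by $z^a$. Here $z$ is any function vanishing on the preimage of the branch locus, and $a$ depends only on $n$, $d$ and $k$. This use of a Noether normalization goes back to \cite{And} and \cite{CLMST}. Third, since $a$ does not depend on the singularities, we may take $z$ to be a very high root of the discriminant. The error then disappears by discreteness of the $V$-filtration.

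Coherence follows from the case $k=0$, proved in \cite{BMP24}, by a d\'evissage. Theorem B is obtained by applying Theorem A to the cyclic covers $y^m=f$.

\section{Preliminaries}

\subsection{Local duality}\label{ss:dual}
For a complex $M$ of $A$-modules, let $M^*$ be the Matlis dual of $H^d_x(M)$. It is unchanged if $M$ is replaced by $M^\wedge$. For $M\in D^-_{\rm coh}(A)$, local duality gives $M^*=\Ext^c_A(M,A)\otimes\wh A$. If $M$ is a module killed by a power of $I$, then
\begin{equation}\label{eq:dual}
M^*=\Hom_A(M,\wh\cH).
\end{equation}
For finite $M$ this holds because $H^i_I(A)=0$ for $i<c$, and the general case follows by taking colimits. Note that $\cH$ is $p$-torsion free, since $H^{c-1}_I(A/p)=0$.

\subsection{Absolute integral closures and test modules}
We use the following two theorems.

\begin{theorem}[{\cite[Theorems 1.1 and 3.1]{Bha}}]\label{thm:bhatt}\leavevmode
\begin{enumerate}
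\item $H^i_x(R^+)=0$ for $i<d$. If $P$ is a domain smooth over $W$, then $P^+/p$ is faithfully flat over $P/p$.
\item If $R$ is a domain and $Y\to\Spec R$ is an alteration, then $R^+/p^N\simeq\RG(Y^+,\cO)/p^N$ for all $N$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Section 6]{BMP24}}]\label{thm:source}
Let $S$ be a domain which is flat and of finite type over $W$. For $\epsilon=1/p^e$ with $e\gg0$, there is an alteration $Y\to\Spec S$ with $p^\epsilon\in\cO_Y$ such that $\Tr(p^\epsilon H^0(Y,\omega_Y))$ is unchanged by further alterations. This module $\tau^a_{\rm alt}(\omega_S)$ is independent of $e$. Its generic fiber is the multiplier module, and its completion at a point of characteristic $p$ is $\tau_+(\omega_{\wh S},p^\epsilon)$.
\end{theorem}

Here $\tau_+(\omega_{\wh S},p^\epsilon)$ is the Matlis dual of the image of $p^\epsilon:\wh S\to\wh S^+$ on top local cohomology.

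\subsection{Derived de Rham complexes}
For an $A$-algebra $S$, put
\[
\bA_k(S)=(\dR_{S/A}/\Fil^{k+1})^\wedge,\qquad \Lambda_j(S)=(\wedge^jL_{S/W})^\wedge[-j].
\]
We extend both functors to $A$-schemes by Zariski descent.

\begin{lemma}\label{lem:dR}
Put $\ell=\binom{n+1+k}{k}$.
\begin{enumerate}
\item The functor $\bA_k$ has a filtration with $\ell$ graded pieces, each isomorphic to some $\Lambda_j$.
\item If $T$ is perfectoid, then $\Lambda_j(T)$ is a free $T$-module of rank one, compatibly with base change between perfectoid rings.
\item If $T$ is perfectoid and $J=\ker(A\otimes_W\Ainf(T)\to T)$, then $\bA_k(T)$ is the divided power envelope of $J$ modulo $J^{[k+1]}$. Its Hodge graded pieces are $\Gamma^j(J/J^2)$. For any lifts $\widetilde x_i\in\Ainf(T)$ of the $x_i$, the module $J/J^2$ is free on $\xi$ and the elements $x_i\otimes1-1\otimes\widetilde x_i$.
\end{enumerate}
\end{lemma}
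\begin{proof}
The transitivity triangle for $W\to A\to S$ filters $\wedge^rL_{S/A}[-r]$ with graded pieces $\wedge^jL_{S/W}[-j]\otimes_A\Gamma^{r-j}\Omega_{A/W}$. As $\Omega_{A/W}$ is free of rank $n$, this gives (1). We have $L^\wedge_{\Ainf(T)/W}=0$, so $L_{T/W}^\wedge=(\xi)/(\xi^2)[1]$, which gives (2). The same vanishing allows us to compute $\bA_k(T)$ relative to $A\otimes_W\Ainf(T)$. There $J$ is a regular ideal, and (3) is \cite[VIII.2.2.2.8]{Ill}.
\end{proof}

In particular, the notation $\bA_k(R^+)$ agrees with that of the introduction. This ring is $p$-torsion free, is killed by $I^{k+1}$, and has $H^i_x=0$ for $i<d$. Since $(\varpi-p)^{k+1}=0$ in it, $\varpi$ divides $p^{k+1}$. Hence, for $\epsilon\le1$,
\begin{equation}\label{eq:pert}
p^{k+1}\tau_k^+(R)_x\subseteq\tau_k^+(R,\varpi^\epsilon)_x\subseteq\tau_k^+(R)_x .
\end{equation}
By \eqref{eq:dual}, the module $\tau_k^+(R,\varpi^\epsilon)_x$ is the annihilator in $(A/I^{k+1})^*$ of the kernel of
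\begin{equation}\label{eq:ker}
\varpi^\epsilon:H^d_x(A/I^{k+1})\to H^d_x(\bA_k(R^+)).
\end{equation}
As $(A/I^{k+1})^*$ is a finite $\wh A$-module, $\tau_k^+(R,\varpi^\epsilon)_x$ is constant for $0<\epsilon\ll1$.

\begin{lemma}\label{lem:complete}
The kernel of \eqref{eq:ker} is unchanged if $R^+$ is replaced by $\wh R^+$. In particular, $\tau^+_k(R,\varpi^\epsilon)_x$ is unchanged if $A$ is replaced by an \'etale neighborhood of $x$ with the same residue field.
\end{lemma}
\begin{proof}
Let $S$ be a finite normal extension of a component of $R$, and let $y$ be a point over $x$. By \cite[Proposition 4.29]{BMP23} and local duality, a class in $H^d_y(S)$ which dies in the absolute integral closure of the completion at $y$ already dies in $H^d_y(S^+)$. So the $R$-algebra maps $R^+\to\wh R^+$ are jointly injective on $H^d_x$. By Lemma \ref{lem:dR} and Theorem \ref{thm:bhatt}(1), they are jointly injective on $H^d_x(\bA_k(-))$. Finally, two choices of $\varpi^\epsilon$ differ by a unit.
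\end{proof}

\subsection{Perfectoidization}
We need two facts from \cite{BS}. A finite algebra $S$ over a perfectoid ring has a universal perfectoid algebra $S_\pfd$ \cite[Theorem 10.11]{BS}. If a map $S\to S'$ of such algebras becomes an isomorphism after inverting $h\in S$, then
\begin{equation}\label{eq:excision}
\mathrm{Cone}(S_\pfd\to S'_\pfd)\simeq\mathrm{Cone}\big((S/h)_\pfd\to(S'/h)_\pfd\big)
\end{equation}
by \cite[Corollary 8.12]{BS}. Recall also that perfectoid rings are reduced.

\begin{lemma}\label{lem:flat}
Let $P$ be a domain \'etale over a polynomial ring over $W$, and let $T$ be a perfectoid $P$-algebra. Then $T\otimes_PP^+$ has a universal perfectoid algebra $T'$, and $T\to T'$ is $p$-completely faithfully flat.
\end{lemma}
\begin{proof}
We argue as in \cite[Proposition 7.11]{BS}. The ring $S=(T\otimes_PP^+)^\wedge$ is $p$-completely faithfully flat over $T$ by Theorem \ref{thm:bhatt}(1). The complex $L^\wedge_{S/T}[-1]$ is a finite free module, by Lemma \ref{lem:dR}(3) for $P\to P^{+\wedge}$. By the Hodge--Tate comparison, the prismatic cohomology of $S$ is $(p,\xi)$-completely flat over $\Ainf(T)$. So is its completed colimit along Frobenius, as Frobenius is bijective on $\Ainf(T)$. Thus $S_\pfd$ is $p$-completely flat over $T$. It is therefore discrete, and it is the universal perfectoid $S$-algebra by \cite[Corollary 8.14]{BS}. It is faithful because every map from $S$ to a perfect field of characteristic $p$ factors through it.
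\end{proof}

\section{A review of the Hodge filtration}

In this section $X=\Spec A[1/p]$. The statements are insensitive to field extension, so in the proofs we may work over $\mathbf C$. Both lemmas are consequences of Saito's theory.

\subsection{Duality with the de Rham complex}
If $C$ is a complex supported on $Z$ with a map $\cO_X\to C$, then evaluation at $1$ gives a map
\[\Ext^c_X(C,\omega_X)=\Hom(C,\RG_Z(\omega_X)[c])\to H^c_Z(\omega_X).\]
For a related use of filtered duality, see \cite{CDO}.

\begin{lemma}\label{lem:hodge}
Let $\rho:Y\to Z$ be a projective resolution and let $C=\RG(Y,\dR_{Y/X}/\Fil^{k+1})$. Then the image of $\Ext^c_X(C,\omega_X)\to H^c_Z(\omega_X)$ is $F_k\IC_Z$.
\end{lemma}
\begin{proof}
Let $e=\dim Y$, and let $\mathcal I$ be the ideal of the graph of $\rho$ in $Y\times X$. By \cite[VIII.2.2.2.8]{Ill}, the complex $\dR_{Y/X}/\Fil^{k+1}$ is represented by the de Rham complex $\cC$ relative to $X$ whose terms are given on the left below. The $j$-th filtered piece of the direct image $\rho_+\omega_Y$ is $\mathbf R\rho_*\cK_j$, with terms given on the right:
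\[
\cC^i=\Omega^i_Y\otimes\cO_{Y\times X}/\mathcal I^{k+1-i},\qquad
\cK_j^{-i}=\Omega_Y^{e-i}\otimes\rho^*F_{j-i}\cD_X .
\]
The sheaf $\rho^*F_j\cD_X$ is the $\cO_Y$-dual of $\cO_{Y\times X}/\mathcal I^{j+1}$, compatibly with the connections. So the wedge product makes $\cK_k$ a differential graded $\cC$-module, and $\Fil^i\cC\cdot\cK_j\subseteq\cK_{j-i}$.

The trace $\rho_+\omega_Y\to\omega_X[c]$ restricts to the Grothendieck trace on $\cK_0=\omega_Y$; see \cite{Sai89}. Together with the product, it gives a filtered map
\[\RG(Y,\cK_k)\to\mathbf R\Hom_X(C,\omega_X[c]).\]
On the $j$-th graded piece, this map comes from the termwise perfect $\cO_Y$-bilinear pairing $\gr_j\cK\otimes\gr^j\cC\to\omega_Y$. It is therefore an isomorphism by Grothendieck duality.

So the image in question is that of $F_k\cH^0\rho_+\omega_Y$ under the trace. By \cite[Th\'eor\`eme 5.3.1]{Sai88}, the filtered module $\cH^0\rho_+\omega_Y$ is the direct sum of $\IC_Z$ and a module supported on a nowhere dense subset of $Z$. The module $H^c_Z(\omega_X)$ has no nonzero section with such support. Hence the trace kills the second summand, and it is the inclusion on the first.
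\end{proof}

\subsection{Cyclic covers and the $V$-filtration}\label{ss:V}
Let $g\in A$ be a nonzerodivisor on $R$, and put $M=\IC_Z$. The intersection cohomology module of the graph of $g|_Z$ in $X\times\Spec K[t]$ is
\[
M_g=\bigoplus_{j\ge0}M\,\partial_t^j\delta,\qquad F_kM_g=\bigoplus_jF_{k-j}M\,\partial_t^j\delta,\qquad\delta=\frac1{t-g}.
\]
Let $V^\bullet$ be the Kashiwara--Malgrange filtration along $t=0$, indexed so that $\partial_tt-\gamma$ is nilpotent on $\gr_V^\gamma$. It is discrete. Let $N$ be a pure Hodge module with no summand supported in $t=0$, and let $v$ be the inclusion of $\{t\neq0\}$. Then \cite[3.2.2, 3.2.3]{Sai88} gives
\begin{equation}\label{eq:saito}
F_kV^{>0}N=V^{>0}N\cap v_*v^*F_kN,\qquad F_kN=\sum_{j\ge0}\partial_t^j\,F_{k-j}V^{>0}N .
\end{equation}
When $Z=X$, the ideal $\cJ_k(g^\lambda)$ is by definition the set of coefficients of $\partial_t^k\delta$ in elements of $F_kV^{>\lambda}M_g$. It is the unit ideal at a point exactly when $\widetilde\alpha(g)>k+\lambda$ there \cite[(1.3.8)]{Sai16}.

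For $m\ge1$, let $R_m=R[y]/(y^m-g)$, viewed as a quotient of $A[y]$. It is again as in Setting \ref{set}. With $t=y^m$, its local cohomology module is
\[\cH_m=\bigoplus_{0\le i<m}\ \bigoplus_{j\ge0}\cH\cdot y^i(t-g)^{-j-1}.\]
Let $r:\cH_m\to\cH$ be the $A$-linear map taking the coefficient of $y^{m-1}(t-g)^{-1}$. Let $M'\subseteq\cH_m[1/p]$ be the intersection cohomology module of $R_m[1/p]$. By $\mu_m$-equivariance we can write $F_kM'=\bigoplus_{0\le a<m}y^{m-1-a}N_a$.

\begin{lemma}\label{lem:V}
We have $F_kV^{>a/m}M_g\subseteq N_a$. If $a\ge k$, then $N_a\subseteq F_kV^{>(a-k)/m}M_g$. Moreover, $r(y^{m-1}F_kV^{>0}M_g)=F_kM$.
\end{lemma}
\begin{proof}
Over $y\neq0$ the map $t=y^m$ is \'etale, and $(M',F)$ is the pullback of $(M_g,F)$. On the summand $y^{m-1-a}M_g[1/t]$ of $M'[1/y]$, the operator $\partial_yy$ acts as $m\,\partial_tt-a$. It follows that $\bigoplus_ay^{m-1-a}V^{(a+\beta)/m}(M_g[1/t])$, indexed by $\beta$, satisfies the axioms of the $V$-filtration along $y=0$. Localization does not change $V^{>0}$, so the first formula in \eqref{eq:saito} gives
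\[F_kV^{>0}M'=\bigoplus_ay^{m-1-a}F_kV^{>a/m}M_g .\]
This proves the first inclusion. The second formula in \eqref{eq:saito} shows that $y^kF_kM'\subseteq F_kV^{>0}M'$, which proves the second inclusion. Finally, taking the coefficient of $\delta$ maps $F_kM_g$ onto $F_kM$ and kills $\partial_tM_g$. By \eqref{eq:saito}, it is already surjective on $F_kV^{>0}M_g$.
\end{proof}

\section{Singularities over a DVR: the generic fiber}

Fix a blowup $\mathcal Y\to\Spec R$ whose generic fiber is a resolution of $Z$. The complex $\bA_k(R)$ lies in nonpositive degrees, and its cohomology is killed by $I^{k+1}$. Thus $H^d_x(\bA_k(R))=H^d_x(H^0\bA_k(R))$, and we get maps
\[H^d_x(A/I^{k+1})\to H^d_x(\bA_k(R))\to H^d_x(\bA_k(\mathcal Y)).\]
Let $\tau_k^{\mathcal Y}\subseteq\wh\cH$ be the annihilator of the kernel of the composition. The complex $\bA_k(\mathcal Y)$ is the $p$-completion of an object of $D^-_{\rm coh}(A)$. So Section \ref{ss:dual} and Lemma \ref{lem:hodge} give
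\begin{equation}\label{eq:Y}
\tau^{\mathcal Y}_k[1/p]=F_k\IC_Z\otimes_A\wh A .
\end{equation}

\begin{lemma}\label{lem:upper}
We have $\tau_k^+(R)_x\subseteq\tau_k^{\mathcal Y}$.
\end{lemma}
\begin{proof}
Let $\mathcal Y^+$ be the disjoint union of the absolute integral closures of the components of $\mathcal Y$. Its affine opens have perfectoid $p$-completions. By Lemma \ref{lem:dR} and Theorem \ref{thm:bhatt}(2), the map $\bA_k(R^+)\to\bA_k(\mathcal Y^+)$ is an isomorphism. Hence $\bA_k(R)\to\bA_k(R^+)$ factors through $\bA_k(\mathcal Y)$.
\end{proof}

\subsection{A splitting from Hodge--Tate theory}
Let $Y^{\rm ad}$ be the adic generic fiber of the $p$-adic completion of $\mathcal Y$. It is smooth, quasi-compact and separated over $K$. Its pro-\'etale site has a basis of affinoid perfectoid objects $U$ lying over affine opens of $\mathcal Y$. Each of them gives a perfectoid ring $T_U=\wh\cO^+(U)$ and a map $\Spec T_U\to\mathcal Y$. Let $Q$ be the $p$-completed cohomology of the sheaf associated with $U\mapsto\bA_k(T_U)$. There is a natural map $\bA_k(\mathcal Y)\to Q$ in $D(A)$.

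\begin{proposition}\label{prop:HT}
The kernel of $H^d_x(\bA_k(\mathcal Y))\to H^d_x(Q)$ is killed by a power of $p$.
\end{proposition}
\begin{proof}
Let $\log\chi\in H^1(\mathrm{Gal}(\overline K/K),\mathbf Z_p)$ be the logarithm of the cyclotomic character. We claim that
\[(1,\ \cup\log\chi):\ \bA_k(\mathcal Y)\oplus\bA_k(\mathcal Y)[-1]\to Q\]
is an isomorphism after inverting $p$. The map respects the filtration of Lemma \ref{lem:dR}(1), so we may replace $\bA_k$ by $\Lambda_j$. After inverting $p$, the complex $\Lambda_j(\mathcal Y)$ becomes $\RG(Y^{\rm ad},\Omega^j)[-j]$, and the sheaf $U\mapsto\Lambda_j(T_U)$ becomes $\wh\cO(j)$.

Let $\nu$ be the projection to the \'etale site. By \cite[Proposition 6.16 and Remark 6.20]{Sch},
\[
R^j\nu_*\wh\cO(j)=\Omega^j,\qquad R^{j+1}\nu_*\wh\cO(j)=\Omega^j\cup\log\chi,
\]
and the other direct images vanish. The first identification is multiplicative, and sends $d\log u$ to the Kummer class of a unit $u$. Up to sign, it is thus the map induced by the cotangent complex; see \cite[Section 8.2]{BMS}. This proves the claim.

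The cohomology modules of the cone are now derived $p$-complete and $p$-power torsion. So each of them is killed by a power of $p$ \cite[Tag 0CQY]{Stacks}. Only finitely many contribute to $H^{d-1}_x$ of the cone.
\end{proof}

\subsection{The comparison up to a uniform error}

\begin{proposition}\label{prop:error}
Let $P$ be as in Lemma \ref{lem:flat}. Let $P\to R$ be a finite $W$-algebra map such that every component of $\Spec R$ dominates $\Spec P$, and suppose that it is \'etale after inverting $0\ne h\in P$. If $z\in A$ maps into $\sqrt{hR}$, then for some $N$,
\[p^Nz^{(d+1)\ell}\,\tau_k^{\mathcal Y}\subseteq\tau_k^+(R)_x,\qquad\ell=\tbinom{n+1+k}{k}.\]
\end{proposition}
\begin{proof}
\emph{Step 1: descent.} Let $P^j$ be the coproduct of $j+1$ copies of $P^{+\wedge}$ in perfectoid $P$-algebras. By Lemma \ref{lem:flat} and Theorem \ref{thm:bhatt}(1), it exists and is $p$-completely flat over $P$. Put
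\[S^j=(P^j\otimes_PR)_\pfd,\qquad Q_0=\Tot\bA_k(S^\bullet).\]
Let $T$ be a perfectoid $R$-algebra, and let $T^\bullet$ be the $p$-completed \v Cech nerve of the map $T\to T'$ of Lemma \ref{lem:flat}. Its terms are perfectoid, so the universal properties give a map $S^\bullet\to T^\bullet$, natural in $T$. By flat descent and Lemma \ref{lem:dR}, we have $\bA_k(T)=\Tot\bA_k(T^\bullet)$. Hence $\bA_k(R)\to\bA_k(T)$ factors through $Q_0$, naturally in $T$. Taking $T=T_U$, we see that $\bA_k(R)\to Q$ factors through $Q_0$.

\emph{Step 2: the local cohomology of each term.} Let $\sigma$ run over the finitely many $P$-algebra maps $R\to P^+$. Put $E^j=\prod_\sigma P^j$, where $R$ acts on the factor $\sigma$ through $\sigma$ and the first map $P^+\to P^j$. The map $P^j\otimes_PR\to E^j$ is an isomorphism after inverting $h$. By \eqref{eq:excision}, the cone of $S^j\to E^j$ is represented by a complex of modules over the reduced ring $(S^j/h)_\pfd$, in which $z=0$. By Lemma \ref{lem:dR}, it follows that $z^\ell$ kills all local cohomology of the cone of $\bA_k(S^j)\to\bA_k(E^j)$.

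For an $R$-module, local cohomology at $x$ is a direct summand of local cohomology at the image of $x$ in $\Spec P$. The local ring of $P$ at that point is regular of dimension $d$. By flatness, $H^i_x(E^j)=0$ for $i<d$, and hence $H^i_x(\bA_k(E^j))=0$ for $i<d$. We conclude that $z^\ell$ kills
\[
H^i_x(\bA_k(S^j))\ \text{ for }i<d,\qquad\text{and}\qquad
\ker\big(H^d_x(\bA_k(S^0))\to H^d_x(\bA_k(E^0))\big).
\]

\emph{Step 3: conclusion.} Let $\eta\in H^d_x(A/I^{k+1})$ die in $H^d_x(\bA_k(R^+))$. Each factor of $E^0$ is the $p$-completed absolute integral closure of a component of $R$. So $\eta$ dies in $H^d_x(\bA_k(E^0))$, and $z^\ell\eta$ dies in $H^d_x(\bA_k(S^0))$. The spectral sequence
\[H^i_x(\bA_k(S^j))\Rightarrow H^{i+j}_x(Q_0)\]
shows that $z^{d\ell}$ kills the kernel of $H^d_x(Q_0)\to H^d_x(\bA_k(S^0))$. Thus $z^{(d+1)\ell}\eta$ dies in $H^d_x(Q_0)$, and by Step 1 it dies in $H^d_x(Q)$. By Proposition \ref{prop:HT}, the class $p^Nz^{(d+1)\ell}\eta$ dies in $H^d_x(\bA_k(\mathcal Y))$, with $N$ independent of $\eta$. Taking annihilators finishes the proof.
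\end{proof}

\subsection{Removing the error}

\begin{theorem}\label{thm:generic}
We have $\tau_k^+(R)_x[1/p]=F_k\IC_Z\otimes_A\wh A$.
\end{theorem}
\begin{proof}
The inclusion $\subseteq$ follows from Lemma \ref{lem:upper} and \eqref{eq:Y}.

For the converse, complete $p$ to a system of parameters of $R$ at $x$. This gives a map $W[z_1,\dots,z_{d-1}]\to R$ which is quasi-finite at $x$. An \'etale neighborhood of $x$ with the same residue field is finite over a domain $P$ \'etale over $W[z_1,\dots,z_{d-1}]$, and this neighborhood lifts to $A$ \cite[Tags 02LK and 04D1]{Stacks}. By Lemma \ref{lem:complete}, we may therefore assume that $R$ is finite over $P$. Every component dominates $\Spec P$ by dimension.

Choose $0\neq h\in pP$ such that $R[1/h]$ is \'etale over $P$, and lift $h$ to $g\in A$. We use the notation of Section \ref{ss:V}. The ring $R_m$ is finite over $P$, is \'etale over $P[1/h]$, and satisfies $y\in\sqrt{hR_m}$. It has a unique point $x'$ over $x$, so completing $\cH_m$ at $x'$ gives $\cH_m\otimes_A\wh A$. Proposition \ref{prop:error} and \eqref{eq:Y}, applied to $A[y]\to R_m$, give
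\[y^aF_kM'\otimes_A\wh A\subseteq\tau_k^+(R_m)_{x'}[1/p],\qquad a=(d+1)\tbinom{n+2+k}{k}.\]
The number $a$ does not depend on $m$.

An $R$-algebra map $R^+\to R_m^+$ induces an $A$-algebra map from $\bA_k(R^+)$ to the ring $\bA_k(R_m^+)$ formed over $A[y]$. Composing a functional with this map and with $r$ shows that $r(\tau_k^+(R_m)_{x'})\subseteq\tau_k^+(R)_x$.

Now choose $m>a$ so large that $V^{>a/m}M_g=V^{>0}M_g$. By Lemma \ref{lem:V},
\[r(y^aF_kM')\supseteq r(y^{m-1}F_kV^{>a/m}M_g)=F_k\IC_Z.\qedhere\]
\end{proof}

\section{Singularities over a DVR: coherence}

We restate Theorem \ref{thm:source} in a form which is stable under extensions. Write $\mathsf H_x=H_x^{d-1}$. For a $p$-torsion free module $N$, we have $\mathsf H_x(N[1/p]/N)=H^d_x(N)$.

\begin{definition}
Let $G$ be a $p$-power torsion $\bA_k(R^+)$-module. We call $G$ \emph{uniform} if the following holds. For every $\epsilon>0$ and every finite $A$-submodule $M\subseteq G$, there is a finite $A$-submodule $M'\supseteq\varpi^\epsilon M$ such that, for all $x$, the map $\varpi^\epsilon:\mathsf H_x(M)\to\mathsf H_x(M')$ kills the kernel of $\mathsf H_x(M)\to\mathsf H_x(G)$.
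\end{definition}

\begin{lemma}\label{lem:uniform}
The module $\bA_k(R^+)[1/p]/\bA_k(R^+)$ is uniform.
\end{lemma}
\begin{proof}
We first treat $G=R^+[1/p]/R^+$ for a domain $R$. A finite submodule $M$ lies in $p^{-N}S/S$ for some $N$ and some finite normal extension $S\subseteq R^+$. We may shrink $\epsilon$. Choose $Y$ as in Theorem \ref{thm:source}, and put $C=\RG(Y,\cO_Y)$. Then $\Tr(p^\epsilon H^0(Y,\omega_Y))$ lies in the trace image of every finite cover of $S$. By duality, $p^\epsilon:H^d_x(S)\to H^d_x(C)$ kills every class which dies in $H^d_x(R^+)$.

Thus, if $\eta\in\mathsf H_x(M)$ dies in $\mathsf H_x(G)$, then $p^\epsilon\eta\in\mathsf H_x(p^{-N}C/C)$ lies in the submodule $H_x^{d-1}(C)/p^N$. The module $H^{d-1}_x(C)$ is Matlis dual to the completion of $\Ext^{c+1}_A(C,A)$. Choose $b$ such that $p^b$ kills the $p$-power torsion of this finite $A$-module. Then $p^\epsilon\eta$ dies in $\mathsf H_x(p^{-N-b}C/C)$, and $b$ is independent of $x$. Theorem \ref{thm:bhatt}(2) gives a map $p^{-N-b}C/C\to G$. Its source is in $D^b_{\rm coh}(A)$, so it factors through a finite submodule $M'\subseteq G$. This $M'$ has the required property.

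Next let $0\to G'\to G\to G''\to0$ be exact, where $G'$ and $G''$ are uniform and $H^{d-2}_x(G'')=0$ for all $x$. We claim that $G$ is uniform. Given $M$, apply the definition to its image in $G''$, obtaining $M''\subseteq G''$. Choose a finite submodule $M_1\supseteq\varpi^\epsilon M$ of $G$ with image $M''$. Apply the definition to $N=M_1\cap G'$, obtaining $N'\subseteq G'$.

Suppose that $\eta\in\mathsf H_x(M)$ dies in $\mathsf H_x(G)$. Then $\varpi^\epsilon\eta\in\mathsf H_x(M_1)$ dies in $\mathsf H_x(M'')$, so it lifts to some $\zeta\in\mathsf H_x(N)$. As $\mathsf H_x(G')\to\mathsf H_x(G)$ is injective, $\zeta$ dies in $\mathsf H_x(G')$. So $\varpi^\epsilon\zeta$ dies in $\mathsf H_x(N')$. Therefore $M'=\varpi^\epsilon M_1+N'$ works for $2\epsilon$, which proves the claim.

The Hodge filtration exhibits the module in the statement as an iterated extension of modules of the first kind, for the components of $R$. These have $H^{d-2}_x=0$ by Theorem \ref{thm:bhatt}(1).
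\end{proof}

\begin{theorem}\label{thm:coherent}
Parts \textnormal{(2)} and \textnormal{(3)} of Theorem A hold.
\end{theorem}
\begin{proof}
Let $L$ be $A/I^{k+1}$ modulo its $p$-power torsion, and let $D=\Ext_A^c(L,A)=(0:_{\cH}I^{k+1})$. Put $\tau_x=\bigcup_{\epsilon>0}\tau_k^+(R,\varpi^\epsilon)_x\subseteq\wh D$. Let $G$ be the module of Lemma \ref{lem:uniform}.

Fix $N$, and let $u:L/p^N\to G$ send $1$ to $p^{-N}$. The connecting map $\mathsf H_x(L/p^N)\to H^d_x(L)$ is dual to the completion of
\[D\to D/p^N\subseteq\Ext^{c+1}_A(L/p^N,A).\]
So the annihilator of $\ker\mathsf H_x(\varpi^\epsilon u)$ is the image of $\tau_k^+(R,\varpi^\epsilon)_x$ in $\wh D/p^N$. Uniformity, applied to the image of $\varpi^\epsilon u$, gives a map $w:L/p^N\to M'$ to a finite module such that
\[\ker\mathsf H_x(\varpi^\epsilon u)\subseteq\ker\mathsf H_x(w)\subseteq\ker\mathsf H_x(\varpi^{2\epsilon}u)\quad\text{for all }x.\]
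Hence the image of $\Ext^{c+1}_A(w,A)$ is a submodule of $D/p^N$ whose completions lie between the images of $\tau_k^+(R,\varpi^{2\epsilon})_x$ and $\tau_k^+(R,\varpi^\epsilon)_x$. Summing over $\epsilon$, we obtain a submodule $D_N\subseteq D/p^N$ whose completion at each $x$ is the image of $\tau_x$.

The modules $D_N$ form a surjective inverse system. Its limit $D_\infty\subseteq D^\wedge$ has completions $\tau_x$, by Krull's intersection theorem. Put $F=D\cap F_k\IC_Z$. Then $F[1/p]=F_k\IC_Z$, because $I^{k+1}$ kills $F_k\IC_Z$ by Lemma \ref{lem:hodge}. By Theorem \ref{thm:generic} and \eqref{eq:pert}, we have $\tau_x\subseteq\wh F$ with $p$-power torsion quotient. Every maximal ideal of $A^\wedge$ contains $p$. It follows that $D_\infty\subseteq F^\wedge$, with quotient killed by a power of $p$. The kernel $\tau_k(R)$ of $F\to F^\wedge/D_\infty$ satisfies (2). It is unique, since a submodule of $\cH$ is determined by its generic fiber and its completions at the points $x$.

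Uniqueness gives compatibility with localization. Together with Lemma \ref{lem:complete} and Theorem \ref{thm:source}, it also identifies $\tau_0(R)$. The two inclusions in (3) hold after inverting $p$, so it remains to check them at $x$. The surjection $\mathrm{pr}:\bA_{k+1}(R^+)\to\bA_k(R^+)$ gives $\tau_k\subseteq\tau_{k+1}$. The derivation $\partial_i\otimes1$ extends to divided power envelopes and induces $\nabla_i:\bA_{k+1}(R^+)\to\bA_k(R^+)$. If $\phi:\bA_k(R^+)\to\wh\cH$ is $A$-linear, then so is $\partial_i\circ\phi\circ\mathrm{pr}-\phi\circ\nabla_i$, and this map sends $\varpi^\epsilon$ to $\partial_i\phi(\varpi^\epsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary D]
By \cite{CDM}, the hypersurface $Z$ is $k$-rational at a point exactly when $f^{-k-1}\in F_k\IC_Z$ there. Apply Theorem \ref{thm:generic}, and identify $(0:_{\wh\cH}f^{k+1})$ with $\wh A/f^{k+1}$.
\end{proof}

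\section{Higher test ideals of pairs}

In this section $B=A^{+\wedge}$, and $x$ runs over the closed points of $\Spec A/p$. Two lifts $\iota$ differ by $\xi$ times a derivation $A\to B$. Two choices of $[f^\flat]$ differ by a factor congruent to $1$ modulo $\xi$. So $\Jac^+(f)$ is independent of the choices.

\subsection{Proof of Theorem B}\label{ss:B}
Apply Section \ref{ss:V} with $R=A$, $g=f$ and $p\nmid m$. Write $\Phi=y^m-f$, so that $R_m=A[y]/\Phi$. For $m\lambda+k<a<m$, consider the ideal
\[\mathfrak t_{m,a}=r\big(y^a\,\Phi^k\,\tau_k(R_m)\big)\subseteq A.\]
Multiplication by $\Phi^k=(t-f)^k$ sends $\partial_t^k\delta$ to $\pm k!\,\delta$ and kills the lower terms. Theorem A and Lemma \ref{lem:V} therefore give
\begin{equation}\label{eq:sandwich}
\cJ_k(f^{a/m})\subseteq\mathfrak t_{m,a}[1/p]\subseteq\cJ_k(f^{(a-k)/m})\subseteq\cJ_k(f^\lambda).
\end{equation}

We now compute the completions. The ring $R_m^{+\wedge}$ is a product of copies of $B$, in each of which $y$ is an $m$-th root of $f$. Fix one copy. Extend $\iota$ by $y\mapsto[y^\flat]$, and take $f^\flat=(y^\flat)^m$. By Taylor's formula, the class $e$ of $\Phi$ in $J/J^2$ has coordinates
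\[-\partial_pf,\quad-\partial_1f,\ \dots,\ -\partial_nf,\quad my^{m-1}\]
in the basis of Lemma \ref{lem:dR}(3). They generate the ideal $\mathfrak j_m=\Jac^+(f)+f^{1-1/m}B$. We have $\Phi^k=k!\,\gamma_k(e)$ in $\Fil^k=\Gamma^k(J/J^2)$, and the coordinates of $\gamma_k(e)$ generate $\mathfrak j_m^k$.

Every $A[y]$-linear map $\Fil^k\to\cH_m\otimes_A\wh A$ extends to $\bA_k(R_m^+)$. This follows from \eqref{eq:dual} at the points over $x$, because the quotient by $\Fil^k$ has no local cohomology below the top degree. Moreover, $r$ identifies the $\Phi$-torsion of $\cH_m$ with $\Hom_A(R_m,A)$, and hence identifies $\Hom_{A[y]}(B,\cH_m\otimes_A\wh A)$ with $\Hom_A(B,\wh A)$. As $\varpi^\epsilon$ acts on $\Fil^k$ by $p^\epsilon$, Theorem A(2) yields
\[\mathfrak t_{m,a}\wh A=k!\sum_{\epsilon>0}\tr_x\big(p^\epsilon f^{a/m}\,\mathfrak j_m^k\big).\]
In particular $\mathfrak t_{m,a}\subseteq k!A$. Define $\tau_k(f^\lambda)=\frac1{k!}\sum_{m,a}\mathfrak t_{m,a}$. The numbers $a/m$ come arbitrarily close to $\lambda$. So \eqref{eq:sandwich} gives the required generic fiber, and the inclusions
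\[f^{a/m}\Jac^+(f)^k\subseteq f^{a/m}\mathfrak j_m^k\subseteq f^{(a-k)/m}\Jac^+(f)^k\]
give the required completions. Uniqueness follows as before. \qed

\begin{remark}
If $V^\bullet$ has no jump in $(\lambda,a/m]$, then Lemma \ref{lem:V} shows that the coefficient of $y^{m-1-a}$ in $\tau_k(R_m)[1/p]$ is all of $F_kV^{>\lambda}M_f$. So Theorem A recovers the bifiltered module itself. By \cite{MP20}, it therefore also recovers the Hodge ideals of the $\mathbf Q$-divisors $\alpha\,\mathrm{div}(f)$, for $f$ reduced and $0<\alpha\le1$.
\end{remark}

\subsection{Proof of Theorem C}\label{ss:C}
As for test ideals of regular rings in characteristic $p$ \cite{BlMS}, flatness converts traces into ideal membership.

\begin{lemma}\label{lem:content}
Let $\mathfrak q\subseteq A$ be $\m_x$-primary and let $\mathfrak b\subseteq B$ be an ideal. Then $\tr_x(\mathfrak b)\subseteq\mathfrak q\wh A$ if and only if $\mathfrak b\subseteq\mathfrak qB$.
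\end{lemma}
\begin{proof}
One direction is clear. Suppose that $b\notin\mathfrak qB$, and let $E$ be the injective hull of $A/\m_x$. Embed $A/\mathfrak q$ in a finite sum of copies of $E$. By Theorem \ref{thm:bhatt}(1), this map stays injective after tensoring with $B$. So $b\otimes\eta\neq0$ for some $\eta\in E$ killed by $\mathfrak q$. Since $\Hom_A(B,\wh A)=\Hom_A(B\otimes E,E)$, there is a $\phi$ with $\phi(b)\eta\ne0$. Then $\phi(b)\notin\mathfrak q\wh A$.
\end{proof}

By the lemma and Krull's intersection theorem, an ideal $\mathfrak a\subseteq A$ satisfies $\tau_k(f^\lambda)\wh A\subseteq\mathfrak a\wh A$ exactly when
\begin{equation}\label{eq:member}
(pf)^\epsilon f^\lambda\Jac^+(f)^k\subseteq(\mathfrak a+\m_x^N)B\quad\text{for all $\epsilon>0$ and all $N$.}
\end{equation}

For (1), the test ideal of \cite{BMP24} on a smooth $W$-scheme may be computed by perturbing along $\mathrm{div}(pf)$; see \cite[Sections 1.3 and 8]{BMP24}. So the two ideals have the same generic fiber and, by the proof of Lemma \ref{lem:complete}, the same completions.

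We next prove (2)--(4) after completing at closed points of characteristic $p$. For (2), multiply two instances of \eqref{eq:member}. For (3), note that $\iota$ and Teichm\"uller lifts are multiplicative. Thus $\partial_p(fg)=g\,\partial_pf+f\,\partial_pg$, and
\[\Jac^+(fg)\subseteq g\Jac^+(f)+f\Jac^+(g).\]
Take $k$-th powers and use \eqref{eq:member}. For (4), extend $u$ to $B\to B_1=A_1^{+\wedge}$. The two resulting lifts $A\to\Ainf(B_1)/\xi^2$ differ by $\xi$ times a derivation. With the chain rule, this gives $\Jac^+(u(f))\subseteq\Jac^+(f)B_1$. Now apply $u$ to \eqref{eq:member}.

It remains to prove (2)--(4) for the ideals $\cJ_k$ at a closed point of a smooth variety in characteristic zero. The varieties, coordinates, functions, maps and the point are defined over a finitely generated domain $\Lambda\supseteq\mathbf Z$. We may assume that over $\Lambda$ the coordinates are \'etale and the point is a section. By \cite{Cas}, $\Lambda$ embeds in $\mathbf Z_{p'}$ for some prime $p'$. The point then specializes to characteristic $p'$, so the previous paragraph and Theorem B apply. The ideals $\cJ_k$ commute with field extension, and the result follows. \qed

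\subsection{The minimal exponent}

\begin{proof}[Proof of Corollary E]
Let $\m_x=(\mathfrak p,p)$. By Theorem B, we have $\widetilde\alpha_{\mathfrak p}(f)\le k+\lambda$ exactly when $\tau_k(f^\lambda)\subseteq\mathfrak p$, that is, when \eqref{eq:member} holds for $\mathfrak a=\mathfrak p$. The complex $B\otimes^{\mathbf L}_AA/\mathfrak p$ is derived $p$-complete, and it is discrete modulo $p$ by flatness. So $B/\mathfrak pB$ is $p$-torsion free and $p$-adically separated. Hence \eqref{eq:member} says that $f^{\lambda+\epsilon}\Jac^+(f)^k\subseteq\mathfrak pB$ for all $\epsilon>0$. All the generators of $\Jac^+(f)$ other than $\partial_pf$ lie in $\mathfrak p$.
\end{proof}

\begin{proof}[Proof of Corollary F]
Let $A=W[x_1,\dots,x_n]$, let $\overline A=A/p$, and let $x$ be the origin. Take $\iota(x_i)=[x_i^\flat]$, and choose an $A$-algebra map $B\to\overline A^+$. The resulting map $A\to W(\overline A^+)$ commutes with Frobenius. So it sends $f$ to $[\overline f]+p[\overline{\Delta(f)}^{1/p}]$ modulo $p^2$. Since $\xi$ maps to a unit multiple of $p$, the element $\partial_pf$ maps to a unit multiple of $\overline{\Delta(f)}^{1/p}$.

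Let $w\in\overline A$ be the image of $f^a\Delta(f)^{kq/p}$. By hypothesis, $(\m_x^{[q]}:w)\subseteq\m_x$ in $\overline A$. By flatness of Frobenius, $\overline fw^{q'}\notin\m_x^{[qq']}$ for large powers $q'$ of $p$. The regular ring $\overline A^{1/qq'}$ is pure in $\overline A^+$. Hence, with $\epsilon=1/qq'$,
\[f^{a/q+\epsilon}(\partial_pf)^k\notin\m_xB.\]
By Lemma \ref{lem:content}, some $A$-linear map $B\to\wh A$ sends this element to $1$. So $p\in\tau_k(f^{a/q})\wh A$. By Theorem B, the ideal $\cJ_k(f^{a/q})$ is trivial at every point specializing to $x$.
\end{proof}

\section{Further questions}

Theorem A(1) involves no perturbation, but our integral objects do, as in \cite{BMP24}. The conjectures in the last section of that paper are not addressed here.

\begin{question}
Is $\tau_k^+(R)_x=\tau_k^+(R,\varpi^\epsilon)_x$ for every $k$ and $0<\epsilon\ll1$?
\end{question}

The ring $\bA_k(R^+)$ can be defined by derived de Rham cohomology over any regular base. Our comparison uses rigid spaces of finite type, in Proposition \ref{prop:HT}.

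\begin{question}
Does Theorem A extend to quotients of arbitrary excellent regular rings of mixed characteristic?
\end{question}

\end{document}
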